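\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\prf}[1]{\par\emph{Proof of Claim #1.}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\ba}{\mathbf a}
\newcommand{\bs}{\mathbf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cl}{\operatorname{Cl}}
\title{On the growth rate in Hilbert's sixteenth problem\\ for plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
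We prove that the number of isotopy types of nonsingular real plane curves of degree $d$ is $\exp(\kappa d^2+o(d^2))$ for a constant $\kappa>0$. In even degree, the types with prescribed numbers of even and odd ovals also have a growth rate, which is a continuous concave function of the two densities.
\end{abstract}

\section{Introduction and statement of the theorems}

Let $d\in\Z_{>0}$. A \emph{curve of degree $d$} is the zero set in $\R P^2$ of a real ternary form of degree $d$ whose complex zero set is nonsingular. A two-sided component of a curve is an \emph{oval}. An oval is \emph{even} or \emph{odd} according to the parity of the number of ovals around it. Let $I_d$ be the number of isotopy types of curves of degree $d$. For even $d$, let $I_d(p,n)$ be the number of types with $p$ even and $n$ odd ovals. Let $\Pi^\circ$ be the interior of the pentagon
\[
 \Pi=\Bigl\{(z_1,z_2)\in\R_{\ge0}^2:\ z_1+z_2\le\tfrac12,\ |z_1-z_2|\le\tfrac38\Bigr\}.
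\]

The first part of Hilbert's sixteenth problem asks for the list of isotopy types~\cite{Viro,Wilson}. Orevkov and Kharlamov~\cite{OK} took up its asymptotic version and proved that $\log I_d$ lies between two positive multiples of $d^2$ for large $d$. In~\cite{KO} they bounded the upper limit of $d^{-2}\log I_d$ by $\frac12\log 2.92$. These estimates leave open whether the growth rate exists. (The abstract of~\cite{KO} writes $I_d$ in the form $\exp(Cd^2+o(d^2))$, but the result there is the upper bound, and we know of no proof of convergence.) We prove convergence, together with a refinement.

\begin{theorem}\label{thm:total}
There is a constant $\kappa\in(0,\infty)$ such that
\[
 \lim_{d\to\infty}\frac{\log I_d}{d^2}=\kappa .
\]
\end{theorem}

\begin{theorem}\label{thm:main}
There is a continuous concave function $F:\Pi\to\R_{\ge0}$ with maximum $\kappa$ such that
\[
 F(z_1,z_2)=F(z_2,z_1),\qquad F(z_1,0)=0,\qquad F(z)>0\quad(z\in\Pi^\circ)
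\]
and, for every $z\in\Pi^\circ$,
\begin{equation}\label{eq:main}
 \lim_{\substack{d\to\infty,\ d\text{ even}\\ (p,n)/d^2\to z}}
 \frac{\log I_d(p,n)}{d^2}=F(z).
\end{equation}
\end{theorem}

We also find the slope of $F$ along the diagonal at the origin (Corollary~\ref{cor:origin}). We do not determine the value of $\kappa$. On the boundary of $\Pi$ we prove only that the upper limit in~\eqref{eq:main} is at most $F(z)$.

\subsection{The forest model and the method of comparison}

The plan comes from Okada's proof of Douglas' conjecture for Kronecker quivers~\cite{Okada}. There, gradings on lattice paths are wrapped in shells, so that several can be joined and afterwards recovered. This gives a product estimate and a growth rate for periodic objects. All other objects are compared with the periodic ones by edits whose fibers are subexponential.

Here the objects are forests of ovals, and a shell is a pair of ovals around a compact affine curve. We join shells by Viro's patchworking~\cite{Viro}; Lemmas~\ref{lem:patch} and~\ref{lem:dissipate} are special cases of his method, and we include their proofs. Patchworking copies of one hypersurface was used by Bihan~\cite{Bihan} to show that normalized maximal Betti numbers converge. For counting we must also recover the pieces.

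The main obstacle is that a projective curve may meet every line in about $d$ points, and then it cannot be put in a shell. We remove these points by an edit at the line at infinity. The edit merges some regions, and so forgets how the small ovals were shared among them. We control this loss by folding the tree of regions onto a tree of height $o(d)$.

\section{A finite model for isotopy types}

\subsection{Forests}

\begin{definition}
A \emph{forest} is a finite multiset of unlabeled rooted trees. Let $\Gamma$ and $\Gamma'$ be forests.
\begin{enumerate}
\item $\Gamma\sqcup\Gamma'$ is their union as multisets.
\item $\langle\Gamma\rangle$ is the tree obtained by joining a new root to the roots of $\Gamma$.
\item $\bs(\Gamma)=(p,n)$, where $p$ and $n$ count the vertices with an even and with an odd number of proper ancestors, respectively.
\end{enumerate}
\end{definition}

Put $\one=(1,1)$. If $\bs(\Gamma)=(p,n)$, then
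\begin{equation}\label{eq:wrap}
 \bs(\langle\Gamma\rangle)=(n+1,p),\qquad
 \bs(\langle\langle\Gamma\rangle\rangle)=(p,n)+\one .
\end{equation}

The \emph{forest of a curve} has the ovals as vertices, and the ancestors of an oval are the ovals around it. A curve has exactly one one-sided component if $d$ is odd and none if $d$ is even. In a given degree, isotopy types therefore correspond bijectively to forests~\cite{Viro}. Let $\cI_d$ be the set of forests of curves of degree $d$, so that $I_d=\#\cI_d$.

A \emph{region} is a component of the complement of the curve. We identify the regions with the vertices of $\langle\Gamma\rangle$. The root is the outer region, and an oval stands for the region just inside it.

\subsection{Closed polynomials}

Let $(r,\theta)$ be polar coordinates on $\R^2$, and let $\rho=x^2+y^2$. We use the following standard fact under the name \emph{stability}. Let $g$ be a smooth function on a compact surface $M$, and let $0$ be a regular value of $g$ and of $g|_{\partial M}$. Then the same holds for each $\tilde g$ that is sufficiently $C^1$-close to $g$, and a small isotopy of $M$ carries $\{g\ge0\}$ to $\{\tilde g\ge0\}$.

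\begin{definition}
A polynomial $f\in\R[x,y]$ is \emph{closed} if its form of highest degree is positive definite and $0$ is a regular value of $f$. For even $D\ge0$, let $\cK_D$ be the set of forests of the zero sets of closed polynomials of degree $D$. For $\ba\in\Z^2$, put
\[
 K_D(\ba)=\#\{\Gamma\in\cK_D:\bs(\Gamma)=\ba\}.
\]
\end{definition}

For a closed polynomial $f$, the set $\{f\le0\}$ is compact. An oval is even exactly when $f<0$ just inside it.

\begin{lemma}\label{lem:basic}
Let $\Gamma\in\cK_D$ and $\Gamma'\in\cK_{D'}$.
\begin{enumerate}
\item $\Gamma\in\cK_{D+2}$, and $\Gamma\in\cI_d$ for every positive $d\ge D$.
\item $\langle\Gamma\rangle\in\cK_{D+2}$ and $\Gamma\sqcup\Gamma'\in\cK_{D+D'}$.
\item Every forest with $N$ vertices belongs to $\cK_{2N}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ and $f'$ be closed polynomials for $\Gamma$ and $\Gamma'$.
\prf{1} Multiplication by $1+\rho$ raises the degree by two and keeps the zero set. To reach an odd degree, multiply also by the equation of a line that misses the zero set. After homogenization there are no real singular points. A small change of coefficients removes the complex singular points and keeps the isotopy type.
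\prf{2} Use $(\rho-R^2)f$ with $R$ large, and the product of $f$ with a distant translate of $f'$.
\prf{3} Start from the constant $1$ and apply Claim 2 inductively.
\end{proof}

\subsection{Known bounds and examples}

We use four known facts.
\begin{enumerate}[label=(F\arabic*)]
\item A curve of degree $d$ has at most $\frac12(d-1)(d-2)+1$ components~\cite{Harnack}. If $d=2k$, then $|p-n|\le\frac32k(k-1)+1$~\cite{Petrovsky}.
\item There are curves of degrees $2k\to\infty$ with $p/k^2\to\frac74$~\cite{Brugalle}.
\item For each $k\ge3$ there is a curve of degree $2k$ with $p=\frac32k(k-1)+1$ and $n=0$.
\item The number $t_N$ of forests with $N$ vertices satisfies $t_N\le4^N$ and $t_N^{1/N}\to\alpha=2.9557\ldots$~\cite{Otter}.
\end{enumerate}
To obtain (F3), recall that Harnack's curve of degree $2k$ has this value of $p$, and that its odd ovals are empty and lie inside one even oval. By~\cite{KenyonOkounkov}, any set of its empty ovals can be contracted to isolated real nodes while the other ovals are kept. Contract the odd ovals. The nodes lie in one region, so adding a small definite form of the right sign erases them all. Facts (F2) and (F3) serve only to identify the domain of $F$ with $\Pi$.

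\section{Shells and periodic growth}

\subsection{The product estimate}

\begin{lemma}[Placing curves side by side]\label{lem:patch}
Let $k\in\Z_{>0}$ and $\Gamma_1,\dots,\Gamma_{k^2}\in\cK_D$. Then
\[
 \Gamma_1\sqcup\dots\sqcup\Gamma_{k^2}\in\cK_{k(D+6)}.
\]
\end{lemma}
\begin{proof}
Put $E=D+6$. The convex function
\[
 \nu(i,j)=\sum_{l=1}^{k-1}\bigl(|i-lE|+|j-lE|+|i+j-lE|\bigr)
\]
divides the triangle $\{i,j\ge0,\ i+j\le kE\}$ into $k^2$ triangles $\sigma$ on which it is affine. Let $\ell_\sigma$ be the affine function equal to $\nu$ on $\sigma$. The gradients $(\beta_\sigma,\gamma_\sigma)$ of the $\ell_\sigma$ are distinct, and
\begin{equation}\label{eq:dominate}
 \ell_\sigma>\ell_{\sigma'}\quad\text{on the interior of }\sigma\qquad(\sigma'\ne\sigma).
\end{equation}

We assign one forest to each triangle $\sigma$. Choose a closed polynomial $f_\sigma$ of degree $D$ for it, translated so that $\{f_\sigma\le0\}$ lies in the open positive quadrant. Let $(a,b)$ be the vertex of $\sigma$ with the right angle. Its coordinates are even. Put
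\[
 g_\sigma=\begin{cases}
 x^{a+2}y^{b+2}f_\sigma(x,y),&\sigma\subseteq(a,b)+\R_{\ge0}^2,\\
 x^{a-2}y^{b-2}f_\sigma(1/x,1/y),&\sigma\subseteq(a,b)-\R_{\ge0}^2.
 \end{cases}
\]
Since $D+4<E$, all exponents of $g_\sigma$ lie in the interior of $\sigma$. There is a compact rectangle $B$ in the open positive quadrant such that every $g_\sigma$ is nonnegative outside $B$ and positive on $\partial B$. The zero set of $g_\sigma$ in $B$ has the same forest as that of $f_\sigma$.

For $t>0$, put
\[
 P_t=\sum_\sigma t^{\ell_\sigma(0)}g_\sigma(t^{\beta_\sigma}x,t^{\gamma_\sigma}y),\qquad
 B_\sigma=\{(x,y):(t^{\beta_\sigma}x,t^{\gamma_\sigma}y)\in B\}.
\]
For small $t$ the rectangles $B_\sigma$ are disjoint, because the gradients are distinct. Outside these rectangles every summand of $P_t$ is nonnegative. In the polynomial
\[
 t^{-\ell_\sigma(0)}P_t(t^{-\beta_\sigma}x,t^{-\gamma_\sigma}y),
\]
a term of $g_{\sigma'}$ with exponent $\mu$ carries the factor $t^{\ell_{\sigma'}(\mu)-\ell_\sigma(\mu)}$. By~\eqref{eq:dominate}, this polynomial tends to $g_\sigma$ as $t\to0$. By stability, for small $t$ the zero set of $P_t$ in $B_\sigma$ is regular, avoids $\partial B_\sigma$, and has the assigned forest.

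Fix such a $t$. We have $\deg P_t<kE$. For small $\delta>0$, the polynomial $P_t+\delta(1+\rho)^{kE/2}$ is positive outside the rectangles and has the same forests inside them. It is the required closed polynomial.
\end{proof}

We call $\langle\langle\Gamma\rangle\rangle$ the \emph{shell} of $\Gamma$. Two ovals are used so that the parities in $\Gamma$ are kept.

\begin{proposition}[Product estimate]\label{prop:product}
Let $D$ and $d$ be even, with $d\ge k(D+10)$. For $\ba_1,\dots,\ba_{k^2}\in\Z_{\ge0}^2$,
\[
 K_d\Bigl(\sum_i\ba_i+k^2\one\Bigr)\ge\frac1{(k^2)!}\prod_iK_D(\ba_i).
\]
\end{proposition}
\begin{proof}
Send $(\Gamma_1,\dots,\Gamma_{k^2})$ to $\bigsqcup_i\langle\langle\Gamma_i\rangle\rangle$. This forest lies in $\cK_d$ by Lemmas~\ref{lem:basic} and~\ref{lem:patch}, and~\eqref{eq:wrap} gives its value of $\bs$. Its components are the shells, so it determines the $\Gamma_i$ up to order.
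\end{proof}

\subsection{Periodic growth}

We use the convention $\log0=-\infty$ and put $c_*=\frac13\log24$.

\begin{definition}
A pair $(z,h)\in\R^2\times\R$ is \emph{attainable} if there are vectors $\ba_d\in\Z_{\ge0}^2$, one for each even $d$, such that
\[
 \lim_{d\to\infty}\frac{\ba_d}{d^2}=z,\qquad
 \liminf_{d\to\infty}\frac{\log K_d(\ba_d)}{d^2}\ge h .
\]
\end{definition}

\begin{proposition}[Periodic growth]\label{prop:periodic}
\leavevmode
\begin{enumerate}
\item The set of attainable pairs is closed and convex.
\item If $K_D(\ba)\ge1$, then the following pair is attainable:
\begin{equation}\label{eq:periodic}
 \left(\frac{\ba+\frac43\one}{(D+20)^2},\ \frac{\log K_D(\ba)-c_*}{(D+20)^2}\right).
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
\prf{1} Let attainable pairs $(z^{(j)},h^{(j)})$ tend to $(z,h)$. Choose increasing thresholds $d_j$ beyond which the $j$th sequence meets both requirements within $1/j$. Using the $j$th sequence for $d_j\le d<d_{j+1}$ shows that $(z,h)$ is attainable.

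For convexity, let $\ba'_d$ and $\ba''_d$ be sequences for two attainable pairs, and let $\omega\in[0,1]$. For large $d$, put $k=\lfloor\sqrt d\rfloor$, and let $D$ be the largest even integer with $k(D+10)\le d$. Then $D\to\infty$, $kD/d\to1$, and $\log((k^2)!)=O(d\log d)$. Apply Proposition~\ref{prop:product} with $\lfloor\omega k^2\rfloor$ of the vectors equal to $\ba'_D$ and the others equal to $\ba''_D$. This attains the combination with weights $\omega$ and $1-\omega$.

\prf{2} Joining all copies at once would cost too large a factorial, so we join them four at a time. Define
\[
 D_0=D,\quad D_{i+1}=2(D_i+10),\qquad
 \mathbf b_0=\ba,\quad \mathbf b_{i+1}=4\mathbf b_i+4\cdot\one,
\]
and put $L_i=\log K_{D_i}(\mathbf b_i)$. Proposition~\ref{prop:product} with $k=2$ gives $L_{i+1}\ge4L_i-\log24$. Hence
\[
 D_i+20=2^i(D+20),\qquad
 \mathbf b_i+\tfrac43\one=4^i\bigl(\ba+\tfrac43\one\bigr),\qquad
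 L_i-c_*\ge4^i(L_0-c_*).
\]
For large even $d$, let $i$ be maximal with $D_i\le\sqrt d$, and put $k=\lfloor d/(D_i+10)\rfloor$. Then $k=O(\sqrt d)$ and $k^24^i/d^2\to(D+20)^{-2}$. For $\ba_d=k^2(\mathbf b_i+\one)$, Proposition~\ref{prop:product} gives
\[
 \log K_d(\ba_d)\ge k^2L_i-O(d\log d).
\]
Dividing by $d^2$ shows that~\eqref{eq:periodic} is attainable.
\end{proof}

\section{Edits}

\subsection{Insertion of ovals}

\begin{lemma}[Insertion]\label{lem:insert}
Let $k$, $p'$, and $n'$ be integers with $1\le p',n'\le k^2$ and $k>0$. Then
\[
 K_{D+16k+2}\bigl(\ba+(p',n')\bigr)\ge K_D(\ba).
\]
\end{lemma}
\begin{proof}
Let $O_j$ be the forest of $j$ isolated vertices. Since $O_0,O_1\in\cK_2$, Lemma~\ref{lem:patch} gives $O_j\in\cK_{8k}$ for $0\le j\le k^2$. By Lemma~\ref{lem:basic}, the forest $\Lambda=O_{p'-1}\sqcup\langle O_{n'}\rangle$ lies in $\cK_{16k+2}$. We have $\bs(\Lambda)=(p',n')$, and the map $\Gamma\mapsto\Gamma\sqcup\Lambda$ is injective.
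\end{proof}

\subsection{Folding a tree}

The \emph{depth} of a vertex is its distance from the root. The \emph{height} of a tree is the largest depth.

\begin{lemma}[Folding]\label{lem:fold}
Let $S$ be a rooted tree with at most $d$ vertices, and let $H\in\Z_{>0}$. There are a rooted tree $S'$ and a surjection $\pi:S\to S'$ with these properties.
\begin{enumerate}
\item $\pi$ preserves the root and sends adjacent vertices to adjacent vertices.
\item $S'$ has height at most $2H$.
\item Each fiber of $\pi$ has at most $(1+d/H)^2$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S_0$ consist of the root and the vertices that have a descendant at distance $H$. This set is closed under taking ancestors. Define $\zeta(i)=\operatorname{dist}(i,2H\Z)$. Map each vertex of $S_0$ of depth $i$ to the vertex $\zeta(i)$ of the path $0,1,\dots,H$, rooted at $0$. Attach each component of $S\setminus S_0$ to the image of its parent, and map it identically. Let $S'$ be the image.
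\prf{1} We have $\zeta(0)=0$ and $|\zeta(i+1)-\zeta(i)|=1$.
\prf{2} The ancestor at distance $H$ of any vertex, if there is one, lies in $S_0$. Thus every vertex is within distance $H$ of $S_0$.
\prf{3} Distinct vertices of equal depth have disjoint sets of descendants. Hence $S_0$ has at most $1+d/H$ vertices of each depth. The function $\zeta$ is injective on each interval $[jH,(j+1)H)$, and at most $1+d/H$ of these intervals contain a depth of $S$.
\end{proof}

\subsection{Dissipating a multiple point}

\begin{lemma}[Dissipation]\label{lem:dissipate}
Let $f=f_0+\dots+f_d$ be a real polynomial, written as a sum of forms, and put $\varphi(\theta)=f_d(\cos\theta,\sin\theta)$. Let $G$ be a real polynomial. Supp�ose that
\begin{enumerate}[label=(\alph*)]
\item $0$ is a regular value of $f$ and of $\varphi$;
\item all terms of $G-f_d$ have degree greater than $d$, and the form of highest degree of $G$ is positive definite;
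\item $0$ is a regular value of $G$ on $\R^2\setminus\{0\}$.
\end{enumerate}
Put $\widehat f=G+\sum_{i<d}t^{d-i}f_i$. Call a zero set \emph{radial} on an annulus if every circle $r=\mathrm{const}$ meets it transversally, once near each zero of $\varphi$ and nowhere else. Choose $R$ large and $r_0>0$ small, and then $t>0$ small.
\begin{enumerate}
\item The zero sets of $f$ on $r\ge R$, of $G$ on $0<r\le r_0$, and of $\widehat f$ on $Rt\le r\le r_0$ are radial.
\item On $r\le R$, the sets $\{\widehat f(tx,ty)\ge0\}$ and $\{f\ge0\}$ differ by a small isotopy. On $r\ge r_0$, so do $\{\widehat f\ge0\}$ and $\{G\ge0\}$.
\item $\widehat f$ is closed, and $\deg\widehat f=\deg G$.
\end{enumerate}
\end{lemma}
\begin{proof}
\prf{1} On the three annuli we have, respectively,
\[
 r^{-d}f-\varphi=O(1/r),\qquad r^{-d}G-\varphi=O(r),\qquad
 r^{-d}\widehat f-\varphi=O(t/r)+O(r).
\]
The same bounds hold for the derivatives in $\theta$, and the zeros of $\varphi$ are simple.
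\prf{2} As $t\to0$, we have $t^{-d}\widehat f(tx,ty)\to f$ and $\widehat f\to G$ coefficientwise. The form of highest degree of $\widehat f$ is that of $G$, so the zeros of $\widehat f$ stay in a fixed disc. Claim 1 gives transversality at $r=R$ and $r=r_0$. Now apply stability.
\prf{3} By Claims 1 and 2, every zero of $\widehat f$ is regular. Hypothesis (b) gives the rest.
\end{proof}

\subsection{Closing a curve at infinity}

\begin{proposition}[Closing map]\label{prop:close}
Let $d\ge3$ and $H=\lceil d/\log d\rceil$. Let $\widehat d$ be the least even integer with $\widehat d\ge d+4H+1$. There is a map
\[
 \Cl_d:\cI_d\longrightarrow\cK_{\widehat d}
\]
with these properties.
\begin{enumerate}
\item If $d$ is even, each coordinate of $\bs(\Cl_d(\Gamma))-\bs(\Gamma)$ has absolute value at most $d$.
\item For an absolute constant $C$, each fiber has at most $\exp\bigl(Cd^2\frac{\log\log d}{\log d}\bigr)$ elements.
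\end{enumerate}
\end{proposition}
\begin{proof}
For each $\Gamma\in\cI_d$, fix a curve with forest $\Gamma$ and a line $L$ transversal to it. Take $L$ as the line at infinity, and let $f=f_0+\dots+f_d$ be the affine equation. Hypothesis (a) of Lemma~\ref{lem:dissipate} holds. If $d$ is even, choose the sign so that $f>0$ on the outer region.

\emph{We first define a height on $L$.} Call an oval \emph{cut} if it meets $L$, and \emph{uncut} otherwise. An uncut oval bounds a disc disjoint from $L$. Hence the outer region and the regions just inside the cut ovals form a subtree $S$ of $\langle\Gamma\rangle$, and $L$ passes through exactly these regions. A cut oval meets $L$ at least twice, so $\#S\le1+d/2\le d$. Let $\pi:S\to S'$ be given by Lemma~\ref{lem:fold}. Its fibers have at most
\[
 b=(1+\log d)^2
\]
vertices. For a point of $L$ in the region $v$, let $\eta$ be the depth of $\pi(v)$ in $S'$. As we move along $L$, the function $\eta$ changes by $\pm1$ at each crossing of an oval. It is zero on both sides of a crossing of the one-sided component. Its minimum is $0$, and its maximum $J$ is at most $2H$.

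\emph{Next we construct a polynomial $G$.} For $1\le j\le J$, let $q_j$ be a product of linear forms, one for each point of $L$ at which $\eta$ passes between $j-1$ and $j$. The number of these points is even. We choose the sign of $q_j$ so that $q_j<0$ exactly where $\eta\ge j$. If $d$ is odd, let $q_0$ be a product of linear forms, one for each point of $L$ on the one-sided component; its degree is odd. If $d$ is even, the index $0$ is omitted. Then
\[
 f_d=e\prod_jq_j
\]
for a definite form $e$. We may assume that $e$ is positive. For odd $d$ this is a choice of the sign of $q_0$. For even $d$ it follows by evaluating at a point of $L$ in the outer region. For numbers $\epsilon_j>0$, put
\[
 G=e\prod_j\Bigl(q_j+\epsilon_j\,\rho^{\lfloor\frac12\deg q_j\rfloor+1}\Bigr).
\]
This polynomial satisfies hypothesis (b) of Lemma~\ref{lem:dissipate}, and $\deg G\le d+2J+1\le\widehat d$.

Regard each $q_j$ as a function on the unit circle. Away from the origin, the $j$th factor vanishes exactly when
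\[
 \epsilon_jr^2=-q_j(\theta)\quad(j\ge1),\qquad \epsilon_0r=-q_0(\theta)\quad(j=0).
\]
Thus its zero set consists of one smooth loop from the origin over each arc of $\{q_j<0\}$. We call these arcs and loops the \emph{arcs} and \emph{petals of level $j$}. If $j'>j$, the closure of an arc of level $j'$ contains no zero of $q_j$. So it lies either inside one arc of level $j$ or outside all of them. Choose $\epsilon_J,\epsilon_{J-1},\dots$ in turn, each sufficiently small. Then the petals are disjoint away from the origin and are nested as their arcs are. Hence hypothesis (c) holds as well. The function $f_d$ has at most $2d$ zeros on the circle, so there are at most $d$ petals.

\emph{Now we define the map.} Let $\widehat f$ be given by Lemma~\ref{lem:dissipate}, and let $\Cl_d(\Gamma)=\widehat\Gamma$ be its forest. By Lemma~\ref{lem:basic}, $\widehat\Gamma\in\cK_{\widehat d}$. Up to isotopy, the new curve is obtained by taking the part of $\{f=0\}$ in a large disc $\Delta$ and joining its ends in pairs, outside $\Delta$, by the petals. Its ovals are the uncut ovals and at most $d$ \emph{new} ovals. By (F1), $\widehat\Gamma$ has at most $d^2$ vertices.

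\prf{1} Let $d$ be even. For both curves, an uncut oval is even exactly when $f<0$ just inside it. So the uncut ovals keep their parities. There are at most $d/2$ cut ovals and at most $d$ new ovals.

\prf{2} The ends of the curve divide $\partial\Delta$ into \emph{gaps}. Each gap lies in a region $v\in S$ of the old curve, and we give it the label $\pi(v)$. We claim that gaps in the same region of the new curve have the same label.

It suffices to consider gaps bordering one component of the complement of the curve inside $\Delta$, or one such component outside $\Delta$. Inside $\Delta$, they lie in the same old region. Outside $\Delta$, consider the component just inside a petal of level $j\ge1$. It borders exactly the gaps with $\eta=j$ in the arc of this petal. Along this arc, the labels form a walk in $S'$ of depth at least $j$. Such a walk visits only one vertex of depth $j$, so these gaps have the same label. The remaining components are the unbounded one and those just inside the petals of level $0$. They border only gaps with $\eta=0$, whose label is the root. This proves the claim.

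Let $\widehat S$ be the subtree of $\langle\widehat\Gamma\rangle$ formed by the outer region and the regions just inside the new ovals. Each of these regions contains a gap. So the labels define a map $\lambda:\widehat S\to S'$. The components of $\langle\Gamma\rangle\setminus S$ and those of $\langle\widehat\Gamma\rangle\setminus\widehat S$ are the same rooted trees, namely the outermost uncut ovals with their contents. We call them \emph{hanging trees}. If a hanging tree is attached to $v\in S$ in the old curve and to $w\in\widehat S$ in the new curve, then
\begin{equation}\label{eq:label}
 \pi(v)=\lambda(w).
\end{equation}

Fix $\widehat\Gamma$, together with a numbering of its vertices. Put $\tau=\frac12\log_4d$, and call a tree \emph{small} if it has at most $\tau$ vertices. Each $\Gamma$ in the fiber is recovered from the following data.
\begin{enumerate}[label=(\roman*)]
\item The subset $\widehat S$, the tree $S$ with a numbering of its vertices, and the maps $\pi$ and $\lambda$, regarded as maps to $\{1,\dots,d\}$.
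\item For each $v\in S$ and each isomorphism class of small trees, the number of hanging trees of that class attached to $v$.
\item For each hanging tree of $\widehat\Gamma$ that is not small, the vertex of $S$ to which it was attached.
\end{enumerate}
Since $\#S\le d$ and $\#\widehat S\le d+1$, there are $e^{O(d\log d)}$ choices in (i). By (F4), there are at most $4^\tau=\sqrt d$ classes of small trees. So there are at most $(d^2+1)^{d\sqrt d}$ choices in (ii). At most $d^2/\tau$ trees occur in (iii). By~\eqref{eq:label}, each of them was attached to one of at most $b$ vertices determined by (i). The logarithm of the size of the fiber is therefore at most
\[
 O(d\log d)+O(d^{3/2}\log d)+\frac{d^2\log b}{\tau}
 =O\Bigl(d^2\,\frac{\log\log d}{\log d}\Bigr).\qedhere
\]
\end{proof}

\section{Interior densities}

\begin{definition}\label{def:F}
For $z\in\R^2$, define $F(z)\in\{-\infty\}\cup\R_{\ge0}$ by
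\[
 F(z)=\limsup_{\substack{d\to\infty,\ d\text{ even}\\ \ba/d^2\to z}}\frac{\log K_d(\ba)}{d^2}.
\]
\end{definition}

The function $F$ is bounded above by (F1) and (F4).

\begin{lemma}\label{lem:F}
\leavevmode
\begin{enumerate}
\item A pair $(z,h)$ is attainable if and only if $h\le F(z)$. In particular, $F$ is concave and upper semicontinuous.
\item $F(z_1,z_2)=F(z_2,z_1)$.
\item For every $z\in\R^2$,
\begin{equation}\label{eq:upper}
 \limsup_{\substack{d\to\infty,\ d\text{ even}\\ (p,n)/d^2\to z}}\frac{\log I_d(p,n)}{d^2}\le F(z).
\end{equation}
\item $F$ is finite exactly on $\Pi$, and it is continuous on $\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
\prf{1} An attainable pair satisfies $h\le F(z)$ by definition. Conversely, let $F(z)$ be finite. Choose $D_j\to\infty$ and $\ba_j$ with $\ba_j/D_j^2\to z$ and $D_j^{-2}\log K_{D_j}(\ba_j)\to F(z)$. The corresponding pairs~\eqref{eq:periodic} tend to $(z,F(z))$. By Proposition~\ref{prop:periodic}, this pair is attainable, and so is $(z,h)$ for $h\le F(z)$. Thus $\{(z,h):h\le F(z)\}$ is closed and convex.
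\prf{2} The injection $\Gamma\mapsto\langle\Gamma\rangle$ gives $K_{D+2}(n+1,p)\ge K_D(p,n)$.
\prf{3} Proposition~\ref{prop:close} gives
\[
 I_d(p,n)\le e^{o(d^2)}(2d+1)^2\max_{|p'-p|,\,|n'-n|\le d}K_{\widehat d}(p',n'),
\]
and $\widehat d/d\to1$.
\prf{4} The set on which $F$ is finite is convex and symmetric by Claims 1 and 2. It lies in $\Pi$ by (F1). It contains $(0,0)$, because the empty forest lies in every $\cK_D$. It contains $(\frac38,0)$ by (F3) and Claim 3. For the curves in (F2), the two inequalities of (F1) force $n/k^2\to\frac14$. So the set contains $(\frac7{16},\frac1{16})$ by Claim 3. It therefore contains all five vertices of $\Pi$. Finally, a finite concave function on a polytope is lower semicontinuous~\cite{GKR}.
\end{proof}

\begin{proposition}\label{prop:interior}
Equation~\eqref{eq:main} holds for every $z\in\Pi^\circ$.
\end{proposition}
\begin{proof}
The upper bound is~\eqref{eq:upper}. For the lower bound, let $d\to\infty$ through even integers with $(p,n)/d^2\to z$. Fix $\delta>0$ so small that
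\[
 z_\delta=\frac{z-\frac12\delta^2\one}{(1-16\delta)^2}
\]
lies in $\Pi$. Put $k=\lceil\delta d\rceil$ and $D=d-16k-2$, so that $D/d\to1-16\delta$. By Lemma~\ref{lem:F}, the pair $(z_\delta,F(z_\delta))$ is attainable. Let $(\ba_D)$ be a sequence that attains it. Then
\[
 \frac{(p,n)-\ba_D}{d^2}\longrightarrow\tfrac12\delta^2\one .
\]
For large $d$, both coordinates of $(p,n)-\ba_D$ thus lie between $1$ and $k^2$. Lemmas~\ref{lem:basic} and~\ref{lem:insert} give
\[
 I_d(p,n)\ge K_d(p,n)\ge K_D(\ba_D).
\]
Hence the lower limit in~\eqref{eq:main} is at least $(1-16\delta)^2F(z_\delta)$. This tends to $F(z)$ as $\delta\to0$, by continuity.
\end{proof}

\section{Boundary values, the origin, and the total count}

\subsection{The values on the axes and the slope at the origin}

\begin{lemma}\label{lem:bounds}
Let $(z_1,z_2)\in\Pi$.
\begin{enumerate}
\item $F(z_1,z_2)\le(z_1+z_2)\log\alpha$.
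\item $F(z_1,z_2)=0$ if $z_2=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
\prf{1} We have $K_d(p,n)\le t_{p+n}$. Apply (F4).
\prf{2} Let $\bs(\Gamma)=(p,n)$. Draw $\langle\Gamma\rangle$ in the plane and read its vertices in depth-first order. The numbers of children of the $n+1$ vertices of even depth form a sequence with sum $p$. Those of the $p$ vertices of odd depth form a sequence with sum $n$. The two sequences determine the tree. Hence $K_d(p,n)\le\binom{p+n}{n}^2$, which is $e^{o(d^2)}$ when $p=O(d^2)$ and $n=o(d^2)$.
\end{proof}

\begin{corollary}\label{cor:origin}
We have $\displaystyle\lim_{s\downarrow0}\frac{F(s,s)}{s}=2\log\alpha$.
\end{corollary}
\begin{proof}
Since $F$ is concave and $F(0,0)=0$, the ratio is nonincreasing in $s$. It is at most $2\log\alpha$ by Lemma~\ref{lem:bounds}. Let $N\ge1$. By Claim 3 of Lemma~\ref{lem:basic}, some $\ba$ with coordinate sum $N$ satisfies $K_{2N}(\ba)\ge t_N/(N+1)$. The point in~\eqref{eq:periodic} with $D=2N$ has coordinate sum $2s_N=(N+\frac83)/(2N+20)^2$. Symmetry and concavity give
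\[
 \frac{F(s_N,s_N)}{2s_N}\ge\frac{\log t_N-\log(N+1)-c_*}{N+\frac83}.
\]
The right-hand side tends to $\log\alpha$ as $N\to\infty$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:total} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:total}]
Put $\kappa=\max F$. This number is finite, and it is positive by Corollary~\ref{cor:origin}. By Lemma~\ref{lem:F}, some pair $(z,\kappa)$ is attainable. By Lemma~\ref{lem:basic}, the set $\cI_d$ contains $\cK_d$ if $d$ is even and $\cK_{d-1}$ if $d$ is odd. Hence
\[
 \liminf_{d\to\infty}\frac{\log I_d}{d^2}\ge\kappa .
\]

For the upper bound, Proposition~\ref{prop:periodic} and Lemma~\ref{lem:F} give
\[
 \log K_D(\ba)\le\kappa(D+20)^2+c_*
\]
for all even $D$ and all $\ba$. By (F1), only $O(D^4)$ vectors $\ba$ occur. Thus $\log\#\cK_D\le\kappa D^2+O(D)$. Since $\widehat d=d+O(d/\log d)$, Proposition~\ref{prop:close} gives
\begin{equation}\label{eq:quantitative}
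 \log I_d\le\kappa d^2+O\Bigl(d^2\,\frac{\log\log d}{\log d}\Bigr).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:F} gives continuity, concavity, and symmetry. Lemma~\ref{lem:bounds} gives $F(z_1,0)=0$, and Proposition~\ref{prop:interior} gives~\eqref{eq:main}. The maximum of $F$ is $\kappa>0$. Each point of $\Pi^\circ$ is a convex combination, with positive weights, of a maximum point and a point of $\Pi$. Since $F\ge0$ on $\Pi$, concavity gives $F>0$ on $\Pi^\circ$.
\end{proof}

\section{A question on maximal curves}

Let $M_d$ be the number of isotopy types of curves of degree $d$ that attain Harnack's bound in (F1). For even $d$, their densities accumulate on the side $z_1+z_2=\frac12$ of $\Pi$. By symmetry and concavity, the maximum of $F$ on this side is at its midpoint. So~\eqref{eq:upper} gives
\[
 \limsup_{d\to\infty,\ d\text{ even}}\frac{\log M_d}{d^2}\le F\bigl(\tfrac14,\tfrac14\bigr).
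\]
Our shells and edits do not preserve maximality, and they give no matching lower bound.

\begin{question}
Does $d^{-2}\log M_d$ converge to $F(\frac14,\frac14)$?
\end{question}

\begin{thebibliography}{99}
\bibitem{Bihan} F.~Bihan, \emph{Asymptotic behaviour of Betti numbers of real algebraic surfaces}, Comment. Math. Helv. 78 (2003), 227--244.
\bibitem{Brugalle} E.~Brugall\'e, \emph{Real plane algebraic curves with asymptotically maximal number of even ovals}, Duke Math. J. 131 (2006), 575--587.
\bibitem{GKR} D.~Gale, V.~Klee, and R.~T.~Rockafellar, \emph{Convex functions on convex polytopes}, Proc. Amer. Math. Soc. 19 (1968), 867--873.
\bibitem{Harnack} A.~Harnack, \emph{Ueber die Vieltheiligkeit der ebenen algebraischen Curven}, Math. Ann. 10 (1876), 189--198.
\bibitem{KenyonOkounkov} R.~Kenyon and A.~Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006), 499--524.
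\bibitem{KO} V.~M.~Kharlamov and S.~Yu.~Orevkov, \emph{The number of trees half of whose vertices are leaves and asymptotic enumeration of plane real algebraic curves}, J. Combin. Theory Ser. A 105 (2004), 127--142.
\bibitem{Okada} S.~Okada, \emph{On Douglas' conjecture for $m$-Kronecker quivers}, arXiv:2611.04862.
\bibitem{OK} S.~Yu.~Orevkov and V.~M.~Kharlamov, \emph{Asymptotic growth of the number of classes of real plane algebraic curves as the degree grows}, J. Math. Sci. 113 (2003), 666--674.
\bibitem{Otter} R.~Otter, \emph{The number of trees}, Ann. of Math. 49 (1948), 583--599.
\bibitem{Petrovsky} I.~Petrowsky, \emph{On the topology of real plane algebraic curves}, Ann. of Math. 39 (1938), 189--209.
\bibitem{Viro} O.~Ya.~Viro, \emph{Real algebraic plane curves: constructions with controlled topology}, Leningrad Math. J. 1 (1990), 1059--1134.
\bibitem{Wilson} G.~Wilson, \emph{Hilbert's sixteenth problem}, Topology 17 (1978), 53--73.
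\end{thebibliography}

\end{document}
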